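\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\rcd}{\mathrm{RCD}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
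\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\title{Effective rigidity of RCD(K,N) spaces with maximal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rank of a virtually polycyclic group is its Hirsch length. Zamora--Zhu proved that an $\rcd(K,N)$ space $X$ of small enough diameter with $\rank(\pi_1(X))=N$ is homeomorphic to an infranilmanifold, and Wang made the homeomorphism bi-H\"older. Neither proof says how small the diameter must be.

We show that $K\diam(X)^2\geq-\exp(-C\log^5N)$ suffices, with $C$ an absolute constant. For solvable fundamental groups the bound $-N^{-C}$ suffices, while $-8/N$ does not. We also disprove the conjecture that rigidity persists for $\rcd(K,N+\varepsilon)$ spaces.
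\end{abstract}

\maketitle

\section{Introduction}

The almost flat manifold theorem of Gromov \cite{Gr} and Ruh \cite{Ru} recognizes infranilmanifolds by a pinching condition on sectional curvature, and the pinching constant can be written down \cite{BK}. Here an \emph{infranilmanifold} is a quotient $\Gamma\backslash G$, where $G$ is a simply connected nilpotent Lie group, $\Phi\leq\Aut(G)$ is finite, and $\Gamma\leq G\rtimes\Phi$ is discrete, cocompact and torsion-free. We always give it a metric induced by a left invariant metric on $G$.

Under a lower Ricci bound one also needs a large fundamental group. Colding \cite{Co} and Cheeger--Colding \cite{CC} treated manifolds with maximal first Betti number, and Mondello--Mondino--Perales \cite{MMP} extended this to $\rcd(K,N)$ spaces. Manifolds whose fundamental group has maximal rank were treated by Kapovitch--Wilking \cite{KW} and Huang--Kong--Rong--Xu \cite{HKRX}. The non-smooth version is the main theorem of \cite{ZZ}, with the regularity of the homeomorphism added in \cite{W2}.

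\begin{theorem}[Zamora--Zhu, Wang]\label{thm:known}
Given $K$ and $N$, there is $\varepsilon(K,N)>0$ such that every $\rcd(K,N)$ space $X$ with $\diam(X)\leq\varepsilon(K,N)$ and $\rank(\pi_1(X))=N$ is bi-H\"older homeomorphic to an $N$-dimensional infranilmanifold.
\end{theorem}

Both proofs argue by contradiction, using Gromov--Hausdorff compactness and the structure of approximate groups \cite{BGT}, so they give no value for $\varepsilon(K,N)$. The later fibration theorems \cite{HHWZ,W3} also rest on compactness. We know of no explicit value in the literature, even for manifolds. Our main result provides one that is quasi-polynomial in the dimension.

\begin{mainthm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $N\geq2$ be an integer, $\varepsilon\in(0,1]$, and $(X,\dd,\mm)$ a compact $\rcd(K,N)$ space of diameter $D$. Let $\Gamma$ be a quotient of $\pi_1(X)$ with $\rank(\Gamma)=N$, and assume that either
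\begin{enumerate}[(i)]
\item $KD^2\geq-\varepsilon^C\exp(-C\log^5N)$, or
\item $KD^2\geq-(\varepsilon/N)^C$ and $\Gamma$ is solvable.
\end{enumerate}
Then $\pi_1(X)=\Gamma$, and there is a homeomorphism $F$ from $X$ to an $N$-dimensional infranilmanifold with
\begin{equation}\label{eq:holder}
\frac{\dd(x,y)^{1+\varepsilon}}{C\sqrt N\,D^{\varepsilon}}\leq\dd(F(x),F(y))\leq(1+\varepsilon)\,\dd(x,y)\quad\text{for all }x,y\in X.
\end{equation}
If $X$ is a closed Riemannian manifold, then $F$ is a diffeomorphism.
\end{mainthm}

Fixing $K$ and taking $D$ small recovers Theorem \ref{thm:known}, now with a H\"older exponent that tends to $1$ like a power of $D$. The constant $C$ is computable, though we do not compute it. Since nothing is assumed about the kernel of $\pi_1(X)\to\Gamma$, we also get torus stability with a polynomial constant.

\begin{corollary}\label{cor:betti}
There is an absolute constant $C$ such that, if $N\geq 2$ is real and $X$ is a compact $\rcd(K,N)$ space with $K\diam(X)^2\geq-N^{-C}$, then every nilpotent quotient of $\pi_1(X)$ has rank at most $N$. If $b_1(X)=N$, then $X$ is bi-H\"older homeomorphic to a flat $N$-torus.
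\end{corollary}

Our second result shows that the pinching must decay at least polynomially in $N$, and that the rank must equal the dimension bound exactly.

\begin{mainthm}\label{thm:sharp}
Let $N\geq3$ be an integer.
\begin{enumerate}[(1)]
\item There is a closed $N$-manifold with $\diam\leq1$ and $\Ric\geq-8/N$ whose fundamental group is polycyclic of rank $N$ and not virtually nilpotent.
\item For all $m,\varepsilon>0$, the complement of an open ball in $\mathbb T^N$ carries the structure of an $\rcd(-1,N+m)$ space of diameter at most $\varepsilon$.
\end{enumerate}
\end{mainthm}

Thus for polycyclic groups the best pinching constant lies between $N^{-C}$ and $8/N$. The spaces in (2) have fundamental group $\Z^N$ and are not aspherical. They disprove, for $N\geq3$, the conjecture in \cite[Section 2.1]{ZZ} that small $\rcd(K,N+\varepsilon)$ spaces of rank $N$ are homeomorphic to infranilmanifolds.

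\subsection{Strategy and Outline}
A growth estimate reduces Theorem \ref{thm:main} to the case $\Gamma\leq G\rtimes\Phi$. We then build an equivariant map $F$ to $G$, one step of the lower central series at a time, so that the pullback of the Maurer--Cartan form is divergence free. For abelian $\Gamma$ this is the harmonic Albanese map, used for torus stability for instance in \cite{CMT}. For almost parallel frames on nilmanifolds see \cite{ACGR}. The vanishing of the Killing form improves the Bochner estimate at each step, so errors do not accumulate along the series.

As in \cite{W2}, we show that $F$ is a homeomorphism on a deep finite cover. The plan of following almost linear functions through all scales by means of a spectral gap is that of the canonical Reifenberg theorem of Cheeger--Jiang--Naber \cite{CJN}. To keep the constants polynomial we replace balls by heat kernel measures and volume by Nash entropy, as Hein--Naber \cite{HN} and Bamler \cite{Ba} do for Ricci flow. In that setting Chow--Koirala \cite{CK} relate entropy, the Fisher metric and splitting maps; Proposition \ref{pro:entropy} and Lemma \ref{lem:singular}(2) are in the same spirit. We separate points using Costa's concavity of entropy power \cite{Cos}.

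Section \ref{sec:related} contains the proof of Theorem \ref{thm:sharp} and what remains open. Section \ref{sec:prelim} collects background, and Section \ref{sec:algebra} the group theory. The map $F$ is constructed in Section \ref{sec:frame} and shown to be a homeomorphism in Section \ref{sec:homeo}.

\section{Related problems and results}\label{sec:related}

Theorem \ref{thm:main} makes the rigidity statement of \cite{ZZ} effective. The accompanying inequality $\rank(\pi_1(X))\leq N$ comes from the Margulis lemma \cite{KW,DSZZ}. We make it effective only for nilpotent quotients.

\begin{question}
Does $K\diam(X)^2\geq-N^{-C}$ force $\pi_1(X)$ to be virtually nilpotent? Does Theorem \ref{thm:main}(ii) hold without solvability?
\end{question}

For the second question it would be enough to have a polynomial bound in Lemma \ref{lem:finite}, which is the only source of a superpolynomial loss.

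\subsection{The size of the constant}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
Put $k=\lfloor(N-1)/2\rfloor\geq N/4$ and $A_0=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Define an automorphism of $(\Z^2)^k$ by $A(z_1,\ldots,z_k)=(A_0z_k,z_1,\ldots,z_{k-1})$. It is semisimple, and its eigenvalues have moduli $e^{\pm a}$ with $a=\frac1k\log\frac{3+\sqrt5}{2}<\frac1k$. On each of the two corresponding $k$-dimensional subspaces, $A$ is a similarity for some inner product $g_\pm$. The metric $dt^2+e^{2at}g_++e^{-2at}g_-$ descends to the mapping torus of $A$, and has diameter less than $3/4$ if $g_\pm$ are small. Its Ricci tensor is $-2ka^2dt^2$, and $2ka^2\leq8/N$. The group $\Z^{2k}\rtimes_A\Z$ has exponential growth. If $N$ is even, multiply by a short circle.
\end{proof}

\subsection{Collapsed spaces}
Zhou \cite{Zh}, building on Hupp--Naber--Wang \cite{HNW}, punctured manifolds at the cost of two extra dimensions; see also Anderson \cite{An}. The following is a weighted version of that surgery. If the cone angle is opened slowly, any positive excess of dimension is enough.

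\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
On $[1,\infty)\times\mathbb S^{N-1}$ take the metric $dr^2+\phi(r)^2g_{\mathbb S^{N-1}}$ and the measure $V(r)^m\,d\mathrm{vol}$. The $(N+m)$-Bakry--\'Emery tensor is $\Ric-m\Hess V/V$, with eigenvalues
\begin{equation}\label{eq:warped}
-(N-1)\frac{\phi''}{\phi}-m\frac{V''}{V},\qquad
-\frac{\phi''}{\phi}+(N-2)\frac{1-\phi'^2}{\phi^2}-m\frac{\phi'V'}{\phi V}.
\end{equation}
For small $\alpha>0$ put $a=m\alpha(1-\alpha)/(N-1)$, and solve
\[\phi''=a\phi/r^2,\qquad\phi(1)=1,\qquad\phi'(1)=0.\]
Since $\phi'$ increases to infinity, there is $R$ with $\phi'(R)=1-\sqrt\alpha$. Set $V=(r/R)^\alpha$. The first expression in \eqref{eq:warped} vanishes. On $[1,R]$ we have $\phi\leq r$, so the second is at least $(\sqrt\alpha-a-m\alpha)/\phi^2\geq0$.

On $[1,R]$ we also have $(\phi-r\phi')'\geq-a$, so $\phi(R)/R\to1$ as $\alpha\to0$. Rescale the metric by $1/R$. The differential equation is scale invariant, hence $\phi\to r$ and $V\to1$ in $C^2([1,2])$ in the new variable. With a fixed cutoff on $[1,2]$, change $\phi$ to $r$ and $V$ to $1$ near $r=2$. Glue the region $r\leq2$ into $\R^N/(5\Z)^N$ in place of a ball of radius $2$.

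The resulting weighted manifold has bounded diameter, totally geodesic boundary, and Bakry--\'Emery tensor at least $-\kappa_\alpha$, with $0<\kappa_\alpha\to0$. A compact smooth weighted manifold with convex boundary and this curvature bound is $\rcd(-\kappa_\alpha,N+m)$ \cite{Han}. Multiply distances by $\sqrt{\kappa_\alpha}$.
\end{proof}

\section{Preliminary material}\label{sec:prelim}

\subsection{Notation}
The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants, which may change from line to line. For tensors, $|\cdot|$ is the Hilbert--Schmidt norm and $|\cdot|_{op}$ the operator norm; for $2$-forms, $|\beta|^2=\sum_{i<j}\beta_{ij}^2$. On a compact space, $\fint$ and $\|\cdot\|_2$ refer to the normalized measure. The singular values of a compact operator are $\sigma_1\geq\sigma_2\geq\cdots$. Throughout, $0<\kappa\leq1$.

\subsection{$\rcd(K,N)$ spaces}
We use the calculus of \cite{AGS,EKS,Gi}, and identify $1$-forms with vector fields. An $\rcd(K,N)$ space is semi-locally simply connected \cite{W1}, and its covers are $\rcd(K,N)$ \cite{MW}. If its diameter is at most $1$, the deck group of a regular cover is generated by the elements that move any given point by at most $3$. The tangent module has a constant dimension $n\leq N$, the rectifiable dimension \cite{BS}. If $n=N$, then $\mm$ is a multiple of $\mathcal H^N$ \cite{BGHZ}.

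For the rest of this section $Y$ is a compact $\rcd(-\kappa,N)$ space. A \emph{test function} is a Lipschitz function $f$ with $\Delta f\in H^{1,2}\cap L^\infty$. Smooth functions of test functions are test functions, there are test partitions of unity, and $\langle\nabla f,\nabla h\rangle\in H^{1,2}\cap L^\infty$ for test functions $f,h$ \cite{Gi}. A function with locally bounded Laplacian is locally Lipschitz \cite{Ji}. Hence a function whose Laplacian is locally in $H^{1,2}\cap L^\infty$ agrees locally with a test function. A \emph{test form} is a finite sum $\sum h_i\,df_i$ with $h_i,f_i$ test functions. The following is \cite[Lemma 3.6.2]{Gi} in integrated form.

\begin{theorem}[Gigli]\label{thm:bochner}
For a test form $\beta$ and a test function $\varphi\geq0$,
\[
\frac12\int|\beta|^2\Delta\varphi\geq\int\varphi\,(|\nabla\beta|^2-\kappa|\beta|^2)-\int\langle d\beta,d(\varphi\beta)\rangle-\int\dv\beta\,\dv(\varphi\beta).
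\]
\end{theorem}

\subsection{Heat flow}
Let $P_t=e^{t\Delta}$, with kernel $p_t$. Write $\nu_{x,t}=p_t(x,\cdot)\mm$, and let $\Var_{x,t}$ be the variance for this probability measure. We only use times with $\kappa t\leq1$. The Bakry--\'Emery estimate \cite{AGS} and the resulting Poincar\'e inequality read
\begin{equation}\label{eq:BE}
|\nabla P_tf|^2\leq e^{2\kappa t}P_t|\nabla f|^2,\qquad\Var_{x,t}f\leq2te^{2\kappa t}P_t|\nabla f|^2(x).
\end{equation}
For $r=\dd(x,\cdot)$, Laplacian comparison \cite{Gi2} gives $\Delta r^2\leq3N+\kappa r^2$, so $\Delta r^4\leq(6N+8)r^2+2\kappa r^4$. Therefore
\begin{equation}\label{eq:moments}
\|\dd(x,\cdot)\|_{L^4(\nu_{x,t})}\leq C\sqrt{Nt}.
\end{equation}
F.-Y. Wang's Harnack inequality, proved in this setting in \cite{Li}, says that for $q>1$ and $f\geq0$,
\begin{equation}\label{eq:harnack}
(P_tf(y))^q\leq P_t(f^q)(x)\exp\left(\frac{q}{q-1}\cdot\frac{e^{2\kappa t}\,\dd(x,y)^2}{4t}\right).
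\end{equation}
The case $q=2$ and duality give
\begin{gather}
\left\|\frac{p_t(y,\cdot)}{p_t(x,\cdot)}-1\right\|_{L^2(\nu_{x,t})}\leq\frac{C\,\dd(x,y)}{\sqrt t}\quad\text{if }\dd(x,y)^2\leq t,\label{eq:chi}\\
P_1|f|\leq C\fint|f|\quad\text{if }\diam(Y)\leq1.\label{eq:ultra}
\end{gather}

\subsection{Entropy and scores}
For a probability measure $\mu$ let $\rho_t$ be the density of $P_t\mu$, and put $\HH=-\int\rho_t\log\rho_t$ and $\II=\int|\nabla\log\rho_t|^2\rho_t$. Then $\HH'=\II=-\int\rho_t\Delta\log\rho_t$. The dimensional Bochner inequality \cite{EKS} for the test function $\log\rho_t$ gives $\II'\leq-\frac2N\II^2+2\kappa\II$. Integrating,
\begin{equation}\label{eq:costa}
\II\leq\frac{Ne^{2\kappa t}}{2t},\qquad e^{2\HH/N}\text{ is a concave function of }\ \hat t:=\frac{e^{2\kappa t}-1}{2\kappa}.
\end{equation}
For $\mu=\delta_x$ we write $\HH(x,t)$ and $\II(x,t)$.

Assume now that $\mm=\mathcal H^N$, and set $\NN(x,t)=\HH(x,t)-\frac N2\log(4\pi et)$. With $r=\dd(x,\cdot)$, Jensen's inequality gives
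\[\HH(x,t)\leq\frac1{4t}\int r^2\,d\nu_{x,t}+\log\int e^{-r^2/4t}\,d\mathcal H^N.\]
Hence $\limsup_{t\to0}\NN(x,t)\leq0$, by the sharp Laplacian and volume comparisons. With \eqref{eq:costa} this yields
\begin{equation}\label{eq:nash}
\partial_t\NN\leq CN\kappa,\qquad\NN(x,t)\leq CN\kappa t.
\end{equation}
At a regular point the rescaled heat kernels converge to the Euclidean one \cite{AHT} and obey Gaussian bounds \cite{JLZ}. So $\NN(x,t)\to0$ as $t\to0$ for almost every $x$. No rate is needed here.

The eigenfunction expansion of $p_t$ converges in Lipschitz norm. Fixing representatives of the gradients of the eigenfunctions therefore defines $\nabla P_tf(z)\in\R^N$, for all $t,f$ and all $z$ outside one null set, with norm at most the slope of $P_tf$ at $z$. For such $z$ and $v\in\R^N$, the \emph{score} is $s_{v,t}=\langle\nabla_z\log p_t(z,\cdot),v\rangle$. It has mean zero for $\nu_{z,t}$, and $\langle\nabla P_tf(z),v\rangle=\int fs_{v,t}\,d\nu_{z,t}$.

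\begin{lemma}\label{lem:score}
If $|v|=1$, then $\int s_{v,t}^2\,d\nu_{z,t}\leq e^{2\kappa t}/2t$ and $\int s_{v,t}^4\,d\nu_{z,t}\leq C/t^2$. In particular,
\begin{equation}\label{eq:reverse}
2t\,|\nabla P_tf(z)|^2\leq e^{2\kappa t}\Var_{z,t}f.
\end{equation}
\end{lemma}

\begin{proof}
Let $a=e^{2\kappa t}/4t$ and $\lambda>0$, and let $\log f$ be bounded. Apply \eqref{eq:harnack} to $z$ and a nearby point $y$, in both orders, with $q=1+\dd(y,z)/\lambda$. Letting $y\to z$ gives, at $z$,
\[|\nabla P_tf|\leq\lambda^{-1}\big(P_t(f\log f)-P_tf\log P_tf\big)+a\lambda P_tf.\]
For $f=e^{\lambda s_{v,t}}$ the left side is at least $\lambda^{-1}P_t(f\log f)$. Thus $\int e^{\lambda s_{v,t}}d\nu_{z,t}\leq e^{a\lambda^2}$. The same holds for $-v$, and the moment bounds follow.
\end{proof}

\subsection{Group theory}\label{sec:groups}
If $S$ generates a group, any subgroup of index $k$ is generated by words of length at most $2k$ in $S^{\pm1}$.

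A finitely generated virtually nilpotent group of rank $N$, divided by its maximal finite normal subgroup, is a discrete cocompact subgroup $\Gamma\leq G\rtimes\Phi$. Here $G$ is simply connected nilpotent of dimension $N$, and $\Phi\leq\Aut(G)$ is a finite group onto which $\Gamma$ projects \cite{De}. The representation of $\Phi$ on the Lie algebra $\g$ is isomorphic to the one on its associated graded algebra. The latter preserves the rational structure given by the lattice $\Gamma\cap G$. So $\g$ is a representation of $\Phi$ defined over $\Q$.

\section{Algebraic Lemmas}\label{sec:algebra}

The first lemma is a quantitative form of the usual ping-pong proof of exponential growth for polycyclic groups (cf.\ \cite{Br}).

\begin{lemma}\label{lem:growth}
Let $\Gamma$ have rank at most $N$ and not be virtually nilpotent. For any generating set, two words of length at most $CN^5$ generate a free semigroup.
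\end{lemma}

\begin{proof}
By the ascending chain condition, we may assume that all proper quotients of $\Gamma$ are virtually nilpotent. Let $A\cong\Z^n$ be a normal subgroup with $n\geq1$ minimal. Then $n\leq N$, and $A\otimes\Q$ is irreducible. So the Zariski closure of the image of $\Gamma$ in $GL_n$ is reductive and virtually nilpotent, and its identity component is a torus. Choose a normal subgroup $\Gamma_0\geq A$ of finite index such that $\Gamma_0/A$ is nilpotent and acts diagonally on $A\otimes\mathbb C$.

Some character $\chi$ of this action has $|\chi|\not\equiv1$. Otherwise $\Gamma_0$ would have bounded, hence finite, image in $GL_n(\Z)$, and $\Gamma$ would be virtually nilpotent. By irreducibility, $V=A\otimes\R$ has no non-zero $\Gamma_0$-invariant vector. A finite-dimensional representation of a nilpotent group without invariant vectors has no cohomology \cite{Ro}, so $H^2(\Gamma/A;V)=0$. Hence the inclusion $A\to V$ extends to a cocycle on $\Gamma$. That is, $\Gamma$ acts affinely on $V$, with $A$ acting by its own translations.

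Write $V=\bigoplus V_\ell$, grouping the characters according to $\ell=\log|\chi|$. The group $\Gamma$ permutes the summands. The stabilizer $\Gamma_\ell$ of $V_\ell$ has index at most $n$. It acts on $V_\ell$, seen as a quotient of $V$, by affine similarities for a suitable inner product. This action has no global fixed point, because of $A$.

Take $\ell\neq0$. One of the generators of $\Gamma_\ell$ of length at most $2n$, say $s$, has similarity ratio different from $1$. So its linear part in $GL_n(\Z)$ has an eigenvalue that is not a root of unity. By Blanksby--Montgomery \cite{BM}, such an algebraic integer has a conjugate of modulus at least $1+1/(Cn^3)$. Hence some $s^k$ with $1\leq k\leq n$ preserves a summand $V_{\ell'}$ and expands it by at least this factor. A negative power $h$ of $s^k$, of length at most $Cn^5$, contracts $V_{\ell'}$ with ratio at most $1/4$.

Some element $t\in\Gamma_{\ell'}$ of length at most $2n$ moves the fixed point $p$ of $h$. The maps $h$ and $tht^{-1}$ send the ball of radius $|p-tp|$ about the midpoint of $p$ and $tp$ to disjoint subsets of itself. So they generate a free semigroup.
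\end{proof}

The holonomy group $\Phi$ can have order $N!$ or more, so we cannot afford to pass to the cover on which it is trivial. We use a spectral gap instead.

\begin{lemma}\label{lem:finite}
Let $n\geq2$, and let $\Phi\leq GL_n(\Q)$ be a finite group generated by $S$. Let $W\subset\R^n$ be a subrepresentation without invariant vectors, with any invariant inner product. Then
\[|v|\leq\Lambda_0\max_{s\in S}|sv-v|\quad\text{for all }v\in W,\]
where $\Lambda_0=\exp(C\log^5n)$. If $\Phi$ is solvable, one can take $\Lambda_0=n^C$.
\end{lemma}

\begin{proof}
For a finite group $P$, let $\delta(P)$ be $1$ plus twice the largest diameter of a connected Cayley graph of $P$. Then $\delta(P)\leq2|P|$, and Schreier's lemma gives $\delta(P)\leq\delta(P/Q)\delta(Q)$ for $Q\trianglelefteq P$.

Each irreducible summand of $W\otimes\mathbb C$ is induced from a primitive representation. So $W\otimes\mathbb C$ is an orthogonal sum of at most $n$ blocks permuted by $\Phi$, each a primitive irreducible representation of its stabilizer. None is trivial, by Frobenius reciprocity. Choose a block in which the component $v_0$ of $v$ has $|v_0|\geq|v|/\sqrt n$, and let $P$ be the image of the stabilizer acting on it. The stabilizer is generated by words of length at most $2n$, and the $P$-average of $v_0$ is zero. Thus $|v_0|\leq2n\,\delta(P)\max_s|sv-v|$, and it remains to bound $\delta(P)$.

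The center $Z$ of $P$ is generated by a root of unity of degree at most $n$ over $\Q$, so $|Z|\leq2n^2$. If $P$ is solvable, then $|P/Z|\leq n^7$, by the P\'alfy--Wolf bound for primitive solvable linear groups \cite[Corollary 1.10, Theorem 3.5]{MaW}. This settles the solvable case.

In general we use the standard description of primitive groups. Let $P_0$ be the Fitting subgroup, $P_1,\ldots,P_k$ the components, and $T_i=P_i/Z(P_i)$ for $i\geq1$. By primitivity, normal subgroups act isotypically, so abelian ones lie in $Z$, and $P_0/Z$ is abelian. The generalized Fitting subgroup $P_0P_1\cdots P_k$ is a central product with a faithful irreducible representation of degree $e_0e_1\cdots e_k\leq n$. Here $|P_0/Z|=e_0^2$, and for $i\geq1$ the number $e_i\geq2$ is the degree of a non-trivial projective representation of $T_i$. The centralizer of this subgroup is $Z$. So $P/Z$ embeds in $\Aut_Z(P_0)\times\Aut(\prod T_i)$, where $\Aut_Z$ denotes the automorphisms fixing $Z$ pointwise. We have
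\[|\Aut_Z(P_0)|\leq e_0^2\,|\Aut(P_0/Z)|\leq e^{C\log^2n},\qquad\Big|\Aut\Big(\prod T_i\Big)\Big|\leq k!\prod|\Aut(T_i)|,\]
and $k\leq\log_2n$.

By the classification of finite simple groups and the degree bounds of Landazuri--Seitz \cite{LS}, $|\Aut(T_i)|\leq\exp(C\log^2e_i)$ unless $T_i$ is an alternating group $A_{n_i}$ with $n_i\geq9$. In that case $n_i\leq e_i+1$ and $|\Aut(T_i)|=2|T_i|$. The product of these alternating groups is therefore a normal subgroup of $P/Z$ of index at most $\exp(C\log^2n)$. Helfgott--Seress \cite{HS} proved $\delta(A_m)\leq\exp(C\log^4m\log\log m)$. Since $\sum\log n_i\leq2\log n$, we get $\delta(P)\leq\exp(C\log^5n)$.
\end{proof}

\section{Frame Theorem}\label{sec:frame}

In this section and the next, $X$ is an $\rcd(-\kappa,N)$ space of diameter at most $1$, with $N\geq2$ an integer. We fix a regular cover $\hat X\to X$ whose deck group is a group $\Gamma\leq G\rtimes\Phi$ as in Section \ref{sec:groups}, with $\dim G=N$. The finite cover $X'=\hat X/(\Gamma\cap G)$ has deck group $\Phi$.

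\begin{lemma}\label{lem:poincare}
Let $W$ be a subrepresentation of $\g\otimes\g$ with an invariant inner product. Every $\Phi$-equivariant $f\in H^{1,2}(X';W)$ of mean zero satisfies $\|f\|_2\leq\Lambda\|\nabla f\|_2$, where $\Lambda=\exp(C\log^5N)$, or $\Lambda=N^C$ if $\Phi$ is solvable.
\end{lemma}

\begin{proof}
We may assume that $W$ is trivial or has no invariant vectors, and that $\Delta f=-\lambda f$ with $\lambda\leq1$ and $\|f\|_2=1$. The function $|\nabla f|^2$ descends to $X$, and $f=e^\lambda P_1f$. So \eqref{eq:BE} and \eqref{eq:ultra} give $\Lip f\leq C\sqrt\lambda$. Choose $x$ with $|f(x)|\geq1$.

If $W$ is trivial, then $f$ descends to $X$ and has mean zero, so $1\leq C\sqrt\lambda$. Otherwise apply Lemma \ref{lem:finite} with $n=N^2$ to $f(x)$ and the generators that move $x$ by at most $3$. This gives $1\leq C\Lambda_0\sqrt\lambda$.
\end{proof}

From now on, $\Psi$ denotes any quantity with
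\[|\Psi|\leq(N\Lambda)^C\kappa^{1/C}.\]
We assume $\kappa\leq(N\Lambda)^{-C_0}$ with $C_0$ a large absolute constant, so that each $\Psi$ is as small as required. The argument has two inductions of unbounded length, one over the lower central series and one over scales. In both, the constants do not change from one step to the next.

Let $\theta$ be the left invariant Maurer--Cartan form of $G$. If $F:\hat X\to G$ is equivariant and locally Lipschitz, then $\omega=F^*\theta$ descends to a $\Phi$-equivariant $\g$-valued form on $X'$. Given an inner product on $\g$ with orthonormal basis $e_i$, let $\omega^i$ be the components of $\omega$, and put
\begin{gather*}
c_{ijk}=\langle[e_i,e_j],e_k\rangle,\qquad B_{ij}=\langle\omega^i,\omega^j\rangle,\\
\EE=\sum_i\|\nabla\omega^i\|_2^2,\qquad L=\operatorname{ess\,sup}|B|_{op}.
\end{gather*}

\begin{theorem}\label{thm:frame}
There are such a map $F$ and a $\Phi$-invariant inner product on $\g$ for which the $\omega^i$ are divergence free test forms, $\fint B=\Id$, and
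\[\EE\leq4N\kappa,\qquad|c|^2\leq6N\kappa,\qquad\|B-\Id\|_2\leq\Psi,\qquad L\leq1+\Psi.\]
In particular, $F$ is $(1+\Psi)$-Lipschitz and $X$ has rectifiable dimension $N$.
\end{theorem}

\begin{proof}
We prove the statement for the successive quotients $G_j$ of $G$ by its lower central series, starting from the trivial group. Since $|\nabla B|^2\leq4L\sum_i|\nabla\omega^i|^2$, Lemma \ref{lem:poincare} shows that whenever $\fint B=\Id$,
\begin{equation}\label{eq:gram}
\|B-\Id\|_2^2\leq4\Lambda^2L\EE.
\end{equation}
Suppose $F_j:\hat X\to G_j$ has been constructed, and mark its data with a bar. Of the estimates we carry forward only $\bar\EE\leq4N\kappa$ and $\bar L\leq2$. By \eqref{eq:gram}, they imply $\|\bar B-\Id\|_2^2\leq1/2$.

\emph{Step 1: lifting the map.}
The kernel $\exp(\mathfrak z)$ of $G_{j+1}\to G_j$ is central. Equivariant lifts of $F_j$ are the sections of a bundle of affine spaces over $X$, so a partition of unity gives a locally Lipschitz one, $F'$. For equivariant $v:X'\to\mathfrak z$, the lift $F=F'\exp(v)$ has $\omega=F'^*\theta+dv$. Fix an auxiliary invariant inner product, and let $v\in H^{1,2}(X';\mathfrak z)$ be the minimizer of $\|\omega\|_2$ with mean zero. It is unique, hence equivariant. The $\mathfrak z$-component of $\omega$ is divergence free by minimality, and the remaining components are those of $\bar\omega$. So $\dv\omega=0$.

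In exponential coordinates $u=\log F$ we have $\omega=du+Q(\bar u)\,d\bar u$ with $Q$ polynomial. By induction, $\Delta u=-\dv(Q(\bar u)\,d\bar u)$ is locally in $H^{1,2}\cap L^\infty$. So the components of $u$ are locally test functions, and those of $\omega$ are test forms.

\emph{Step 2: the inner product.}
For $\alpha\in\g_{j+1}^*$ write $\omega^\alpha=\alpha\circ\omega$ and define $|\alpha|=\|\omega^\alpha\|_2$. This is $\Phi$-invariant and extends the norm on $\g_j^*$. To see that it is a norm, suppose $\omega^\alpha=0$. The form $\bar\omega$ is onto $\g_j$ on a set of positive measure. So the equation $d\omega=-\frac12[\omega,\omega]$ shows that $\alpha$ vanishes on all brackets. Then $\alpha\circ\log$ is a homomorphism to $\R$ that is constant on the image of $F$. It vanishes on the image of the lattice $\Gamma\cap G$, so $\alpha=0$.

Extend the orthonormal basis of $\g_j^*$ to one of $\g_{j+1}^*$, and call the earlier indices \emph{old}. Then $\fint B=\Id$, and $c_{abk}=0$ unless $a$ and $b$ are old. From $d\omega^k=-\frac12\sum c_{abk}\,\omega^a\wedge\omega^b$ and Theorem \ref{thm:bochner} with $\varphi=1$,
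\begin{equation}\label{eq:energy}
\sum_k|d\omega^k|^2\leq\tfrac12\bar L^2|c|^2,\qquad\EE\leq\tfrac12\bar L^2|c|^2+N\kappa.
\end{equation}

\emph{Step 3: a rough bound on $c$.}
Let $D_{abk}=\fint\langle\nabla_{\omega^a}\omega^b,\omega^k\rangle$. It is antisymmetric in $b,k$, because $\dv\omega^a=0$. Therefore
\[\tilde c_{abk}:=D_{abk}-D_{bak}=-\fint d\omega^k(\omega^a,\omega^b)=\sum_{p,q}c_{pqk}\fint B_{pa}B_{qb}.\]
As $\fint B=\Id$, this says that
\begin{equation}\label{eq:ctilde}
\tilde c_{abk}-c_{abk}=\sum_{p,q}c_{pqk}\fint(B-\Id)_{pa}(B-\Id)_{qb}.
\end{equation}
Restrict to old $a,b$ and arbitrary $k$. Then the right side of \eqref{eq:ctilde} has norm at most $\|\bar B-\Id\|_2^2\,|c|\leq|c|/2$. On the same range of indices, Bessel's inequality gives $\sum D_{abk}^2\leq\bar L\bar\EE$. Hence $|c|\leq4(\bar L\bar\EE)^{1/2}$, and by \eqref{eq:energy},
\begin{equation}\label{eq:rough}
|c|^2+\EE\leq CN\kappa.
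\end{equation}

\emph{Step 4: the bound on $L$.}
Let $|\alpha|=1$ and $w=|\omega^\alpha|^2$. Apply Theorem \ref{thm:bochner} with $\varphi=p_s(x,\cdot)$, $s\leq1$. We have $|d\omega^\alpha|\leq2|c|$, and $\int|\nabla\varphi|\leq C\sqrt{N/s}$ by \eqref{eq:costa}. So
\[\partial_sP_sw\geq-2\kappa L-C|c|^2-C|c|\sqrt{LN/s}.\]
The function $|B-\Id|$ descends to $X$, so \eqref{eq:ultra} gives $P_1w\leq1+C\|B-\Id\|_2$. Integrate over $s\in(0,1]$, use \eqref{eq:gram} and \eqref{eq:rough}, and take the supremum over $\alpha$. The result is $L\leq1+\Psi+\Psi\sqrt L+2\kappa L$. Since $L$ is finite, $L\leq1+\Psi\leq2$, and then $\|B-\Id\|_2\leq\Psi$.

\emph{Step 5: recovering the constant.}
Now \eqref{eq:ctilde} gives $|\tilde c-c|\leq\Psi|c|$ over all indices. By the antisymmetry of $D$, we have $2D_{abk}=\tilde c_{abk}-\tilde c_{bka}+\tilde c_{kab}$. Moreover,
\[\sum_{a,b,k}(c_{abk}-c_{bka}+c_{kab})^2=3|c|^2,\]
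because each cross term is a multiple of $\sum_b\tr(\ad_{e_b}^2)$, which vanishes by nilpotency. Thus $(\frac34-\Psi)|c|^2\leq|D|^2\leq L\EE$, again by Bessel's inequality. Since $\bar L\leq L$, substitution into \eqref{eq:energy} gives $\EE\leq(\frac23+\Psi)\EE+N\kappa$. So $\EE\leq4N\kappa$ and $|c|^2\leq6N\kappa$, which closes the induction.

Finally, $\Lip F\leq\sqrt L$ by the Sobolev-to-Lipschitz property, and $B$ is invertible on a set of positive measure.
\end{proof}

\section{From entropy to a homeomorphism}\label{sec:homeo}

By Theorem \ref{thm:frame} we may take $\mm=\mathcal H^N$. Put
\[b=\sqrt{6N\kappa},\qquad T=\kappa^{-1/2}.\]
Then $1/T$, $\kappa T$ and $b\sqrt T$ are all of the form $\Psi$.

The elements of $\Gamma$ that move some point of $G$ by at most $2/b$ lie in finitely many conjugacy classes. By residual finiteness, there is a normal subgroup $\Gamma_1\leq\Gamma\cap G$ of finite index in $\Gamma$ such that all balls of radius $1/b$ in $G$ inject into $M=\Gamma_1\backslash G$. We work on the compact space $Y=\hat X/\Gamma_1$, with the induced map $F:Y\to M$.

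In the left invariant frame, the differential of $\exp$ at $v$ is $\sum_k(-\ad_v)^k/(k+1)!$, and $|\ad_v|_{op}\leq b|v|$. So cutting off $\log$ between the radii $1/(4b)$ and $1/(2b)$ gives a map $\psi:G\to\g=\R^N$ whose first and second left invariant derivatives have operator norms at most $C$ and $Cb$. For $x\in Y$, define the \emph{chart at $x$} by $u=\psi(F(x)^{-1}F)$, extended by zero. Since $\dv\omega^i=0$, we have $\Delta u=\sum B_{ij}\,e_ie_j\psi$. Hence
\begin{equation}\label{eq:chart}
\begin{gathered}
|u(y)|\leq C\,\dd(F(x),F(y)),\qquad\Lip u\leq C,\\
|du-\omega|_{op}\leq Cb\,\dd(x,\cdot),\qquad|\Delta u|\leq CNb.
\end{gathered}
\end{equation}

\begin{proposition}\label{pro:entropy}
For all $x\in Y$ and $t\leq10T$, one has $|\NN(x,t)|\leq\Psi$.
\end{proposition}

\begin{proof}
Stein's maximal inequality \cite{St} gives $\|\sup_tP_t|B-\Id|\,\|_2\leq C\|B-\Id\|_2\leq\Psi$. If $\eta_t=(tP_t|\nabla\omega|^2)^{1/2}$, then the function $\int_0^{10T}\eta_t\,dt/t$ has mean at most $2\sqrt{10T\EE}\leq\Psi$. So there is a point $x_0$ with
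\[\NN(x_0,0^+)=0,\qquad\sup_tP_t|B-\Id|(x_0)\leq\frac12,\qquad\int_0^{10T}\eta_t(x_0)\frac{dt}t\leq\Psi.\]
Fix $t\leq10T$. Write $\nu=\nu_{x_0,t}$, $\eta=\eta_t(x_0)$ and $a=N^2\sqrt{\kappa t}$, and let $u$ be the chart at $x_0$. The matrix $R=(\int B\,d\nu)^{-1/2}$ has operator norm at most $\sqrt2$. Put $\tilde u=Ru$, $\tilde\omega=R\omega$ and $\tilde B=RBR$. Then $\int\tilde B\,d\nu=\Id$, and $\|\tilde B-\Id\|_{L^2(\nu)}\leq C\eta$ by \eqref{eq:BE}.

Consider the vector field $V=\sum\tilde u_i\tilde\omega^i$. By \eqref{eq:chart} and \eqref{eq:moments},
\[\int\dv V\,d\nu=\int\langle d\tilde u,\tilde\omega\rangle\,d\nu=N+O(a),\qquad\int|d\tilde u|^2\,d\nu=N+O(a).\]
Also $|\int\tilde u\,d\nu|\leq CNbt$. So \eqref{eq:BE} gives $\int|\tilde u|^2d\nu\leq2t(N+Ca)$, and then
\[\int|V|^2d\nu\leq\int|\tilde u|^2d\nu+\|\tilde B-\Id\|_{L^2(\nu)}\|\tilde u\|_{L^4(\nu)}^2\leq2t(N+Ca+CN\eta).\]
Integration by parts and Cauchy--Schwarz give $(\int\dv V\,d\nu)^2\leq\II(x_0,t)\int|V|^2d\nu$. Therefore
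\[2t\,\partial_t\NN(x_0,t)=2t\,\II(x_0,t)-N\geq-C(a+N\eta).\]
Integrating from $0$, we get $\NN(x_0,10T)\geq-\Psi$.

For unit $v$ we have $\langle\nabla\HH(\cdot,t)(z),v\rangle=-\int s_{v,t}\log p_t(z,\cdot)\,d\nu_{z,t}$. By Lemma \ref{lem:score}, \eqref{eq:BE} and \eqref{eq:costa}, this is at most $C\sqrt{N/t}$. The function $\NN(\cdot,10T)$ descends to $X$, so its oscillation is at most $C\sqrt{N/T}\leq\Psi$. Now apply \eqref{eq:nash}.
\end{proof}

\subsection{Almost linear functions}
Fix $x\in Y$. Let $\LL_t$ be the space of mean zero functions in $L^2(\nu_{x,t})$. Other functions are regarded as elements of $\LL_t$ by subtracting their mean. Define the compact operators
\[S_t=\sqrt2\,P_t:\LL_{2t}\to\LL_t,\qquad A_t=S_t^*.\]
Explicitly, $(A_th)\,\nu_{x,2t}=\sqrt2\,P_t(h\,\nu_{x,t})$. In $\R^N$ the operator $S_t$ has the singular value $1$ on linear functions, and the next one is $1/\sqrt2$. A similar picture holds on $Y$.

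\begin{lemma}\label{lem:singular}
There is an absolute constant $\gamma\in(0,1)$ such that for all $t\leq2T$:
\begin{enumerate}[(1)]
\item $\sigma_1(S_t)\leq1+\Psi$.
\item $\sigma_N(S_tS_{2t})\geq1-\Psi$ and $\sigma_N(S_t)\geq1-\Psi$.
\item $\sigma_{N+1}(S_t)\leq1-\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $f\in\LL_{2t}$ and $0<s<2t$, let $q_s(f)=e^{2\kappa s}P_s|\nabla P_{2t-s}f|^2(x)$. Theorem \ref{thm:bochner} gives
\begin{equation}\label{eq:q}
\partial_sq_s(f)\geq2P_s|\Hess P_{2t-s}f|^2(x)\geq0.
\end{equation}
Differentiating $P_s((P_{2t-s}f)^2)(x)$ in $s$ gives
\begin{equation}\label{eq:qnorm}
\|f\|^2=(2+\Psi)\int_0^{2t}q_s(f)\,ds,\qquad\|S_tf\|^2=(4+\Psi)\int_0^tq_s(f)\,ds.
\end{equation}
This proves (1), in fact for $t\leq4T$.

(2) Let $\mathsf J(z,r)=\int|\nabla_zp_r(z,w)|^2/p_r(z,w)\,d\mm(w)$. It is the trace of the quadratic form $v\mapsto\int s_{v,r}^2\,d\nu_{z,r}$. It is non-increasing in $r$, by the semigroup property and Cauchy--Schwarz. The chain rule gives $(\partial_r-\Delta)\HH=\mathsf J$.

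Let $\xi=\Psi$ be a positive bound for $|\NN|$ given by Proposition \ref{pro:entropy}. Put $\tau=4t$ and $s=\sqrt\xi\,t$. Duhamel's formula gives
\[\int_0^sP_r\mathsf J(\cdot,\tau)(x)\,dr\geq\HH(x,\tau+s)-P_s\HH(\cdot,\tau)(x)\geq\frac N2\log\Big(1+\frac s\tau\Big)-2\xi.\]
So $2\tau\mathsf J(\cdot,\tau)$ has mean at least $N-\Psi$ for the probability measure $\frac1s\int_0^s\nu_{x,r}\,dr$. It is at most $N+\Psi$ almost everywhere, by Lemma \ref{lem:score}. The mean of $\dd(x,\cdot)^2$ for the same measure is at most $CNs$. Hence there is a point $z$, at which scores are defined, with
\[\dd(x,z)^2\leq\Psi t,\qquad2\tau\mathsf J(z,\tau)\geq N-\Psi.\]
Put $f_v=\sqrt{2\tau}\,s_{v,\tau}$. The form $v\mapsto\Var_{z,\tau}f_v$ has trace at least $N-\Psi$ and eigenvalues at most $1+\Psi$. So for every unit vector $v$,
\[\Var_{z,\tau}f_v=1+\Psi,\qquad|\nabla P_\tau f_v(z)|\geq\frac{1-\Psi}{\sqrt{2\tau}}.\]
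By \eqref{eq:reverse}, $\Var_{z,t}(P_{3t}f_v)\geq\frac14-\Psi$.

By Lemma \ref{lem:score}, $\|P_{3t}f_v\|_{L^4(\nu_{z,t})}\leq\|f_v\|_{L^4(\nu_{z,\tau})}\leq C$. So by \eqref{eq:chi}, replacing $z$ with $x$ changes both variances by at most $\Psi$. The $f_v$ therefore span an $N$-dimensional subspace of $\LL_{4t}$ on which $S_tS_{2t}=2P_{3t}$ multiplies norms by at least $1-\Psi$. The bound on $\sigma_N(S_t)$ follows from (1).

(3) Suppose $\sigma_{N+1}(S_t)>1-\gamma$, with $\gamma$ small and $\Psi\leq\gamma$. Restrict the quadratic forms $q_s$ to the span of the first $N+1$ singular vectors $f_1,\ldots,f_{N+1}$. By (2), $\sum_{i\leq N+1}(1-\sigma_i^2)\leq3\gamma$. So \eqref{eq:qnorm} gives $\int_0^t\tr(q_{s+t}-q_s)\,ds\leq C\gamma$, and by monotonicity $\tr(q_{3t/2}-q_t)\leq C\gamma/t$. By \eqref{eq:q}, there is $s\in[t,3t/2]$ such that the functions $h_i=P_{2t-s}f_i$ satisfy
\[\sum_i\int|\Hess h_i|^2\,d\nu_{x,s}\leq C\gamma/t^2.\]
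Let $U$ be the Gram matrix of the $\nabla h_i$. By \eqref{eq:qnorm} and monotonicity, $\int U\,d\nu_{x,s}\geq\Id/5t$.

We use the square root estimate of Araki--Yamagami \cite{AY}. For $\epsilon>0$ let $R=(U+\epsilon\,\Id)^{1/2}$. At a given point, rotate the indices so that $U$ is diagonal. Then the $\nabla h_i$ are orthogonal, $|\nabla h_i|\leq R_{ii}$, and
\[\nabla R_{ij}=\frac{\Hess h_i(\nabla h_j)+\Hess h_j(\nabla h_i)}{R_{ii}+R_{jj}}.\]
Hence $|\nabla R|^2\leq4\sum|\Hess h_i|^2$. Apply \eqref{eq:BE} and let $\epsilon\to0$. For $R=U^{1/2}$, with mean $\bar R$, we get
\[\int|R-\bar R|^2\,d\nu_{x,s}\leq C\gamma/t.\]
For small $\gamma$ it follows that $\bar R^2=\int\big(U-(R-\bar R)^2\big)\,d\nu_{x,s}\geq\Id/6t$. But $U$ is the Gram matrix of $N+1$ vectors in dimension $N$, so $R$ is singular almost everywhere. Thus $|R-\bar R|^2\geq1/6t$ almost everywhere. This is a contradiction if $\gamma$ is a small enough absolute constant.
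\end{proof}

For $t\leq2T$, let $E_t\subset\LL_t$ be the span of the first $N$ singular vectors of $A_t$. Call two subspaces \emph{$\Psi$-close} if their orthogonal projections differ by at most $\Psi$ in operator norm. Parts (1) and (3) of Lemma \ref{lem:singular} imply:
\begin{itemize}
\item[$(*)$] An $N$-dimensional subspace of $\LL_t$ on which $\|A_th\|\geq(1-\Psi)\|h\|$ is $\Psi$-close to $E_t$.
\end{itemize}
Let $t\leq T$. By Lemma \ref{lem:singular}(2), there is an $N$-dimensional subspace $W\subset\LL_t$ on which $\|A_{2t}A_th\|\geq(1-\Psi)\|h\|$. Applying $(*)$ to $W$ and to $A_tW$ shows that $A_tE_t$ is $\Psi$-close to $E_{2t}$. Also, $A_t(E_t^\perp)$ is orthogonal to $A_tE_t$.

Write $h=h'+h''$ with $h'\in E_t$ and $h''\perp E_t$. We conclude that there is a number $\delta=\Psi\leq\gamma/100$, independent of $x$ and $t\leq T$, with
\[\|(A_th)'\|\geq(1-\delta)\|h'\|-\delta\|h''\|,\qquad\|(A_th)''\|\leq\delta\|h'\|+(1-\gamma)\|h''\|.\]
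In terms of the cones $\CC_t=\{h\in\LL_t:\|h''\|\leq\|h'\|\}$, this gives
\begin{align}
h\in\CC_t&\implies A_th\in\CC_{2t}\ \text{ and }\ \|(A_th)'\|\geq(1-2\delta)\|h'\|,\label{eq:in}\\
h\notin\CC_t&\implies\|(A_th)''\|\leq(1-\gamma/2)\|h''\|.\label{eq:out}
\end{align}

\begin{lemma}\label{lem:pairing}
Let $u$ be the chart at $x$. For $t\leq T$ and $h\in\CC_t$,
\[\Big|\int uh\,d\nu_{x,t}\Big|\geq C^{-1}t^{\frac12+4\delta}\|h\|.\]
\end{lemma}

\begin{proof}
We first identify $E_s$ for $s\in[T,2T]$. For a unit vector $\alpha$, put $u_\alpha=\langle u,\alpha\rangle$. By \eqref{eq:chart}, \eqref{eq:moments}, and \eqref{eq:ultra} applied on $X$ to $|B-\Id|$, we have $P_r|\nabla u_\alpha|^2(x)=1+\Psi$ for $1\leq r\leq4T$. For $r\leq1$ this quantity is at most $C$. Moreover, $P_r|u_\alpha\Delta u_\alpha|(x)\leq\Psi$ and $|P_ru-u|\leq\Psi\sqrt r$ for $r\leq4T$. Integrating $P_r\Delta(u_\alpha^2)(x)$ in $r$, we find
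\[\Var_{x,s}u_\alpha=2s(1+\Psi)\quad\text{for }T\leq s\leq4T.\]
So for $s\in[T,2T]$ the functions $u_i/\sqrt{2s}\in\LL_s$ are orthonormal up to $\Psi$, and
\[\Big\langle A_s\frac{u_\alpha}{\sqrt{2s}},\frac{u_\alpha}{\sqrt{4s}}\Big\rangle_{\LL_{2s}}=\frac{\langle u_\alpha,P_su_\alpha\rangle_{\LL_s}}{2s}=1+\Psi.\]
By $(*)$, their span is $\Psi$-close to $E_s$.

Now let $t_k=2^kt$, and choose $m\geq0$ with $t_m\in[T,2T)$. Put $h_0=h$ and $h_{k+1}=A_{t_k}h_k$. The signed measures $\mu_k=2^{-k/2}h_k\,\nu_{x,t_k}$ satisfy $\mu_{k+1}=P_{t_k}\mu_k$. By \eqref{eq:in}, each $h_k$ lies in its cone, and
\begin{equation}\label{eq:hk}
\|h_k\|\leq\sqrt2\,(1-2\delta)^{k-m}\|h_m'\|.
\end{equation}
The first paragraph gives $|\int u\,d\mu_m|\geq(1-\Psi)\sqrt{2t}\,\|h_m'\|$. On the other hand,
\[\Big|\int u\,d\mu_{k+1}-\int u\,d\mu_k\Big|\leq t_k\|\Delta u\|_\infty2^{-k/2}\|h_k\|\leq CNb\sqrt{t\,t_k}\,\|h_k\|.\]
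By \eqref{eq:hk}, these errors are dominated by a geometric series with sum at most $CNb\sqrt{tT}\,\|h_m'\|\leq\Psi\sqrt t\,\|h_m'\|$. So
\[\Big|\int u\,d\mu_0\Big|\geq\sqrt t\,\|h_m'\|\geq C^{-1}\sqrt t\,(t/T)^{4\delta}\|h\|.\]
Finally $T^{4\delta}\leq2$, because $\delta\log T$ is of the form $\Psi$.
\end{proof}

\subsection{Local injectivity and openness}

\begin{proposition}\label{pro:injective}
If $x,y\in Y$ and $0<r=\dd(x,y)\leq1$, then
\[\dd(F(x),F(y))\geq\frac{r^{1+8\delta}}{C\sqrt N}.\]
\end{proposition}

\begin{proof}
Put
\[k_t=\frac{\sqrt t}{r}\left(\frac{p_t(y,\cdot)}{p_t(x,\cdot)}-1\right)\in\LL_t.\]
Then $A_tk_t=k_{2t}$, and $\|k_t\|\leq C$ for $r^2\leq t\leq T$ by \eqref{eq:chi}. We claim that
\begin{equation}\label{eq:klower}
\|k_t\|^2\geq\frac1{CN}-\Psi\frac t{r^2}\quad\text{for }r^2\leq t\leq T.
\end{equation}
Let $\HH(t)$ be the entropy of $\mu_t=\frac12(\nu_{x,t}+\nu_{y,t})$, and put
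\[j(t)=\HH(t)-\tfrac12\HH(x,t)-\tfrac12\HH(y,t)\geq0.\]
This is the average of the relative entropies of $\nu_{x,t}$ and $\nu_{y,t}$ with respect to $\mu_t$. Replacing the reference measure $\mu_t$ by $\nu_{x,t}$ only increases the average, so $j(t)\leq r^2\|k_t\|^2/t$.

Let $s=r^2/(CN)$ with $C$ large. By \eqref{eq:moments}, $\nu_{x,s}$ and $\nu_{y,s}$ give mass at least $3/4$ to the disjoint balls of radius $r/2$ about their centers. Pinsker's inequality gives $j(s)\geq1/8$. By Proposition \ref{pro:entropy},
\[\frac{e^{2\HH(t)/N}}{4\pi e}=t\,e^{2(j(t)+\Psi)/N}\quad\text{for }t\leq10T.\]
Recall that $\hat t=(1+\Psi)t$. So for a suitable constant $\xi=\Psi$, the function $e^{2\HH(t)/N}/(4\pi e)-(1-\xi)\hat t$ is non-negative on $(0,10T]$, and is at least $s/8N$ at $t=s$. It is concave in $\hat t$ by \eqref{eq:costa}, hence at least $s/16N$ on $[s,T]$. Therefore $j(t)\geq s/(Ct)-\Psi$ on this interval, which proves \eqref{eq:klower}.

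Let $m=\lceil C\log N\rceil$ with $C$ large. Since $2^m$ is polynomial in $N$, we have $2^mr^2\leq T$, and \eqref{eq:klower} gives $\|k_t\|^2\geq1/(C_1N)$ for $r^2\leq t\leq2^mr^2$, with $C_1$ independent of this choice of $C$. If $k_t\notin\CC_t$ for all $t=r^2,2r^2,\ldots,2^mr^2$, then \eqref{eq:out} gives $\|k_{2^mr^2}\|\leq\sqrt2(1-\gamma/2)^m\|k_{r^2}\|$, a contradiction. So $k_t\in\CC_t$ for one of these times. By Lemma \ref{lem:pairing}, the chart $u$ at $x$ satisfies
\[|P_tu(y)-P_tu(x)|=\frac r{\sqrt t}\Big|\int uk_t\,d\nu_{x,t}\Big|\geq\frac{r^{1+8\delta}}{C\sqrt N}.\]
Since $|P_tu-u|\leq CNbt\leq\Psi r^2$, the same bound holds for $|u(y)|$ with a larger $C$. We conclude by \eqref{eq:chart}.
\end{proof}

We do not yet know that $Y$ is a manifold, so openness needs a proof.

\begin{proposition}\label{pro:open}
The map $F:Y\to M$ is open.
\end{proposition}

\begin{proof}
Suppose that $F(y)$ is not interior to $F(U)$ for some small ball $U$ about $y$. By Proposition \ref{pro:injective}, $F(y)\notin F(\partial U)$. So there is $p\notin F(\overline U)$, very near $F(y)$, such that a nearest point to $p$ in $F(\overline U)$ is $F(x)$ with $x\in U$. Then $F(U)$ misses a small open geodesic ball with $F(x)$ on its boundary. Hence, for the chart $u$ at $x$, there are a unit vector $\alpha$ and a finite constant $C'$ with $u_\alpha\leq C'\dd(x,\cdot)^2$ on $Y$.

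Let $t\to0$, allowing $C'$ to depend on everything except $t$. Since $|P_tu_\alpha(x)|\leq C't$, we get $\|u_\alpha\|_{L^1(\nu_{x,t})}\leq C't$. Also $\|u_\alpha\|_{L^4(\nu_{x,t})}\leq C'\sqrt t$. By interpolation, $\|u_\alpha\|_{L^2(\nu_{x,t})}\leq C't^{2/3}$.

On the other hand, by Lemma \ref{lem:pairing}, all $N$ singular values of the map $E_t\to\R^N$, $h\mapsto\int uh\,d\nu_{x,t}$, are at least $t^{1/2+4\delta}/C$. So $\|u_\alpha\|_{L^2(\nu_{x,t})}\geq t^{1/2+4\delta}/C$. As $4\delta<1/6$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Rescale so that $D=1$, and let $-\kappa$ be the right side of (i) or (ii). Then $X$ is $\rcd(-\kappa,N)$. By Bishop--Gromov, the cover with deck group $\Gamma$ has volume entropy at most $\sqrt{N\kappa}$. If $\Gamma$ were not virtually nilpotent, Lemma \ref{lem:growth} would make this entropy at least $1/(CN^5)$. So $\Gamma$ is virtually nilpotent. Divide it by its maximal finite normal subgroup. If the constant in the theorem is large, we are now in the setting of Section \ref{sec:frame}, with $8\delta\leq\varepsilon$ and $\Lip F\leq1+\varepsilon$.

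By Propositions \ref{pro:injective} and \ref{pro:open}, $F:Y\to M$ is a local homeomorphism of compact spaces, hence a covering map. So is its lift $F:\hat X\to G$. Since $G$ is simply connected, the lift is an equivariant homeomorphism. Thus $\hat X$ is simply connected, so $\pi_1(X)=\Gamma$ and the finite normal subgroup was trivial. Moreover, $\Gamma$ acts freely on $G$, and $F$ descends to a $(1+\varepsilon)$-Lipschitz homeomorphism from $X$ to the infranilmanifold $\Gamma\backslash G$.

Given $x,y\in X$, lift a minimizing geodesic from $F(x)$ to $F(y)$ to $M$, and pull it back to $Y$. This path joins a lift of $x$ to a lift of $y$. So it contains a point at distance exactly $\dd(x,y)\leq1$ from its initial point. Proposition \ref{pro:injective} applied to these two points gives the lower bound in \eqref{eq:holder}.

Finally, let $X$ be a closed Riemannian manifold. Then $F$ is smooth by elliptic regularity. For a unit vector $v$ at $x\in Y$, put $k_t=\sqrt t\,s_{v,t}$, so that $A_tk_t=k_{2t}$ and $\|k_t\|\leq1$. Pairing $k_t$ with a smooth function whose gradient at $x$ is $v$ shows that $\liminf_{t\to0}\|k_t\|^2\geq1/2$. By \eqref{eq:out}, $k_t\in\CC_t$ for a sequence $t\to0$. Along it, Lemma \ref{lem:pairing} gives $|\partial_vP_tu|\geq t^{4\delta}/C$ for the chart $u$ at $x$. Since $u$ is smooth, $|\partial_vP_tu-\partial_vu|\leq C't$ with $C'$ independent of $t$. So $\partial_vu\neq0$, and $F$ is a diffeomorphism.
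\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
A finitely generated nilpotent group of rank greater than $N$ has a quotient of rank $n=\lfloor N\rfloor+1$. Since $X$ is also $\rcd(K,n)$, Theorem \ref{thm:frame} would give $X$ rectifiable dimension $n>N$, which is impossible. The second statement is Theorem \ref{thm:main}(ii) for $\Gamma=\Z^N$.
\end{proof}

\end{document}
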